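\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[round]{natbib}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\p}{\textup{P}}
\newcommand{\e}{\textup{E}}
\newcommand{\cov}{\textup{Cov}}
\newcommand{\bx}{\bm{x}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\bo}{\bar{\omega}}
\newcommand{\List}{\textup{\textsc{List}}}
\newcommand{\Search}{\textup{\textsc{Search}}}
\newcommand{\Solve}{\textup{\textsc{Solve}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{\bf Variable Screening without Marginal Signals:\\ Faster Learning of Juntas under Dependent Designs}
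\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A response can be determined by $s$ of $p$ binary predictors and yet be independent of every $s-1$ of them. Finding such signals is known as the junta problem. Enumeration takes time about $p^s$. The best known algorithm, due to G.~Valiant in 2012, takes time about $p^{\omega s/4}$, where $\omega\le 9/4$ is the exponent of matrix multiplication, and it requires the predictors to be independent fair coins. We remove this requirement and lower the exponent. For fixed $s$, an iterative screening procedure recovers the signals of an arbitrary noiseless response in time $p^{0.5611s+O(1)}$ under any unknown design that satisfies a positivity condition and a concentration condition. Such designs include biased product distributions, Markov chains and latent Gaussian designs with polynomially growing eigenvalues. The signals may have any positive joint law, and no marginal effect, heredity or random perturbation is assumed. Under the uniform design the time is $2^{O(s)}p^{\omega s/4.01+O(1)}$, which improves Valiant's exponent whatever the value of $\omega$. The proof rests on a structure theorem: signals always reveal themselves through their own distribution, through a correlation of moderate order, or through a polynomial identity of low degree modulo two.
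\end{abstract}

\noindent{\it Keywords:} Variable screening; Junta problem; Interaction detection; Dependent predictors; Correlation immunity; Matrix multiplication

\section{Introduction}\label{sec:intro}

Sure independence screening \citep{fan2008} ranks predictors one at a time, and so overlooks signals that act only in combination. The random subspace ensemble (RaSE) of \citet{tian2021} addresses this by scoring random groups of at most $D$ predictors. Its guarantee calls for order $(p/D)^d$ groups when $d$ signals must be seen together before any of them is noticed. Iteration reduces this number when some signals can be found first. A basic question remains: how fast can one screen when nothing is assumed about the way in which the signals enter the response?

The cleanest form of the question is the \emph{junta problem} \citep{blum1997}. The predictors are binary, and the response is an unknown function of $s$ of them. For the uniform design, \citet{mossel2004} reduced the cost from $p^s$ to about $p^{\omega s/(\omega+1)}$, where $\omega$ is the exponent of matrix multiplication. They used a dichotomy that goes back to \citet{siegenthaler1984}: a Boolean function either correlates with a product of few variables, or has low degree over the field $\F$. \citet{valiant2015}, in work first presented in 2012, showed how to find a correlated product of $t$ variables in time about $p^{\omega t/3}$; see also \citet{karppa2018}. This gave the exponent $\omega/4$. To our knowledge it has since improved only through $\omega$, which is now known to be at most $9/4$ over every field \citep{openai2026,li2026}.

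Real predictors are neither unbiased nor independent. Polynomial-time algorithms exist when the parameters of a product distribution \citep{kalai2009} or of a Markov random field \citep{chandrasekaran2025} are perturbed at random. The perturbation creates low-order effects, however, and so removes the case of interest here. For a fixed dependent design the dichotomy above is false (Example \ref{ex:majority}), and we know of no earlier guarantee with an exponent close to $\omega/4$.

This paper makes three contributions. First, we prove a trichotomy that replaces Siegenthaler's dichotomy and holds for every positive joint law of the signals (Theorem \ref{thm:tri}). Second, we turn it into an iterative screening procedure that recovers the signal set exactly, in time $p^{0.5611s+O(1)}$, for a broad class of unknown dependent designs (Theorem \ref{thm:main}). Third, for the uniform design we obtain the exponent $\omega/4.01$, with polynomial dependence on $2^s$ (Theorem \ref{thm:uniform}). The last gain is numerically small, but it shows that $\omega/4$ is not the exponent of the junta problem.

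Several ideas are borrowed. The use of annihilating polynomials comes from cryptanalysis \citep{courtois2003}. One step of the trichotomy is in the spirit of the bound of \citet{fdf2007} on correlation immunity. Amplifying correlations and aggregating candidates with random signs follow \citet{valiant2015} and \citet{karppa2018}, and our listing routine is a variant of the sketch of \citet{pagh2013}. The passage from $4$ to $4.01$ adapts the device of adding and subtracting a term with exchanged indices, which \citet{alman2026} used to refute the hyperclique hypothesis. We select the exchanges by linear codes, much as \citet{alon2012} did to construct induced matchings. A refutation of the related $k$-clique hypothesis has also been announced (see the references in \citealp{ameli2026}). We have not been able to consult it, and it may contain a statement close to our Proposition \ref{prop:transform}.

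Section \ref{sec:framework} describes the procedure, and Section \ref{sec:theory} states its guarantees. Section \ref{sec:examples} gives examples of designs. Section \ref{sec:discussion} discusses limitations and open problems. All proofs are in the appendix.

\section{An Iterative Screening Framework}\label{sec:framework}

We observe independent copies of $(\bx,y)$, where $\bx\in\{0,1\}^p$ has an unknown law, called the design, and $y=f(\bx)\in\{0,1\}$. The signal set $S^*$ consists of the variables on which $f$ depends. We are given a bound $s\ge|S^*|$, with $s\le p$. A response with more values can be handled by screening for the indicator of each value and taking the union.

Write $[p]=\{1,\dots,p\}$ and $\chi_T(\bx)=\prod_{j\in T}(-1)^{x_j}$. A \emph{cell} of $W\subseteq[p]$ is an event $\{\bx_W=a\}$. It is \emph{mixed} if $f$ takes both values on it. All polynomials are multilinear. An \emph{annihilator} of a Boolean function $f$ is a nonzero polynomial over $\F$ that vanishes on $f^{-1}(0)$ or vanishes on $f^{-1}(1)$. Finally, $\bar\bx=\bx-\hat\bmu$, where $\hat\bmu$ is a preliminary estimate of $\bmu=\e\bx$.

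\subsection{Three screening steps}

The procedure uses three subroutines, which are specified in the appendix.
\begin{enumerate}[(i)]
\item $\List(\phi,\ell,\epsilon)$ takes a function $\phi(\bx,y)$ with values in $[-1,1]$. It returns a short list containing every tuple $(i_1,\dots,i_\ell)$ with $|\e[\phi\,\bar x_{i_1}\cdots\bar x_{i_\ell}]|\ge\epsilon$.
\item $\Search(t,\rho)$ works within a mixed cell, with the two classes resampled to have equal weight. If some $\chi_T$ with $|T|\le t$ has correlation at least $\rho$ in absolute value with the response, it returns a set whose correlation is at least a fixed power of $\rho$.
\item $\Solve(d)$ works within a mixed cell. If the restriction of $f$ has an annihilator of degree at most $d$, it returns a variable of an annihilator of least degree.
\end{enumerate}
The last two use only the variables that are not fixed by the cell.

\subsection{The iterative procedure}

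For $k\ge5$, put
\[
d_k=\lfloor k/4.012\rfloor,\qquad m_k=\lfloor (k-2)/3\rfloor,\qquad \ell_k=k-m_k-1 .
\]
Then $1\le d_k\le m_k+1$ and $\ell_k\le(2k+1)/3$. Algorithm \ref{alg:screen} maintains a set $W$ of recruited variables, a guess $k$ for the number of signals still missing, and a counter $q$. It is started at $(\emptyset,s,0)$, and every step uses fresh observations. The constant $\pi$ is that of Assumption \ref{as:pos} below, and the constants $\epsilon$ and $\eta$ are fixed in Appendix \ref{app:main}.

\begin{algorithm}[ht]
\caption{$\textsc{Screen}(W,k,q)$}\label{alg:screen}
If no cell of $W$ is mixed, output the variables on which the observed truth table depends, and halt the whole procedure\;
If $k\le4$, apply line 1 to $W\cup T$ for every $T$ with $|T|\le k$, and return\;
\For{each mixed cell $\{\bx_W=a\}$}{
For $b\in\{0,1\}$ and $1\le\ell\le\ell_k$, run $\List(\one(\bx_W=a,y=b),\ell,\pi^{|W|}\epsilon)$. For each listed tuple that forms a set $T$ of $\ell$ distinct variables outside $W$, call $\textsc{Screen}(W\cup T,k-\ell,0)$\;
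If $\Search(k-d_k,\epsilon)$ returns $T$, call $\textsc{Screen}(W\cup T,k-j,0)$ for $j=1,\dots,k$, and also $\textsc{Screen}(W\cup T,k,q+1)$ provided that $q+1\le2/\eta$\;
If $\Solve(d_k)$ returns $j$, call $\textsc{Screen}(W\cup\{j\},k-1,0)$\;
}
\end{algorithm}

\subsection{Connections with RaSE and interaction detection}

Like iterative RaSE, Algorithm \ref{alg:screen} uses earlier findings to guide later ones. Iterative RaSE and forward interaction screening \citep{hao2014} gain speed from signals that are visible at low order, whereas Algorithm \ref{alg:screen} needs no such signal. The step $\Search$ takes the place of scoring subspaces one by one. The step $\List$ treats dependence among the predictors as a source of information, and $\Solve$ handles the responses that neither of these can see.

\section{Theoretical Analysis}\label{sec:theory}

Let $\omega\in[2,9/4]$ be the larger of the exponents of matrix multiplication over $\mathbb Q$ and over $\F$. Put $\bo=(4.012/4.01)\,\omega>\omega$. Two $N\times N$ matrices can then be multiplied in $O(N^{\bo})$ operations. The kernel of such a matrix can be found at the same cost \citep{ibarra1982}. We count arithmetic operations, and drawing an observation costs $p$. The symbol $O(1)$ in an exponent always denotes an absolute constant.

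\subsection{Exact recovery}

\begin{assumption}[Positivity]\label{as:pos}
There is $\pi>0$ such that $\p(x_j=b\mid\bx_{-j})\ge\pi$ for all $j\in[p]$ and $b\in\{0,1\}$.
\end{assumption}

\begin{assumption}[Concentration]\label{as:conc}
There are $L\ge1$ and $\theta\in[1/2,2/3]$ such that two independent copies $\bx,\bx'$ satisfy
\[
\big(\e\,|\langle\bx-\bmu,\bx'-\bmu\rangle|^s\big)^{1/s}\le Lp^{\theta}.
\]
\end{assumption}

\begin{remark}
Assumption \ref{as:pos} makes $S^*$ identifiable. Assumption \ref{as:conc} says that two centered observations are nearly orthogonal. It plays the role of the concentration and largest-eigenvalue conditions of \citet{fan2008}. Neither assumption involves $f$.
\end{remark}

\begin{theorem}[Exact recovery under dependent designs]\label{thm:main}
Fix $s$, $\pi$, $L$ and $\theta$, and let $c=\max\{\theta,\omega/4.01\}$. For every design satisfying Assumptions \ref{as:pos} and \ref{as:conc} and every $f$ with $|S^*|\le s$, with probability $1-O(1/p)$ Algorithm \ref{alg:screen} outputs $S^*$ in time $O(p^{cs+O(1)})$. The implied constant factors depend only on $s$, $\pi$ and $L$. In particular, $c<0.5611$ whenever $\theta\le0.56$.
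\end{theorem}

For the uniform design no branching is needed, and $s$ may grow with $p$.

\begin{theorem}[The junta problem]\label{thm:uniform}
If $\bx$ is uniform on $\{0,1\}^p$, then $S^*$ and $f$ can be recovered with probability at least $1-\delta$ in time $2^{O(s)}\,p^{\omega s/4.01+O(1)}\log(2/\delta)$.
\end{theorem}

\subsection{Why signals cannot hide}

The next theorem concerns the signals alone. Its three alternatives correspond to the three screening steps.

\begin{theorem}[Trichotomy]\label{thm:tri}
Let $k\ge2$, $m=\lfloor(k-2)/3\rfloor$ and $1\le d\le m+1$. Let $\bx$ have any law with full support on $\{0,1\}^k$, let $f:\{0,1\}^k\to\{0,1\}$ be nonconstant, and let $\mu_1,\dots,\mu_k\in(0,1)$ be arbitrary. At least one of the following holds.
\begin{enumerate}[(i)]
\item $\e\big[\one(f(\bx)=b)\prod_{j\in T}(x_j-\mu_j)\big]\ne0$ for some $b\in\{0,1\}$ and some $T$ with $1\le|T|\le k-m-1$.
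\item $\cov(f(\bx),\chi_T(\bx))\ne0$ for some $T$ with $|T|\le k-d$.
\item $f$ has an annihilator of degree at most $d$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof has two parts. If (i) and (ii) fail, then the signals are exactly independent once the two classes are given equal weight, although only about $2k/3$-wise independence was assumed. Their biases are arbitrary real numbers, so the parity count in Siegenthaler's argument is unavailable. We replace it by reduction modulo a prime above $2$ in a valuation ring of $\mathbb R$.
\end{remark}

The following two lemmas make alternatives (i) and (iii) algorithmic.

\begin{lemma}\label{lem:list}
Suppose Assumption \ref{as:conc} holds, $\hat\bmu\in[0,1]^p$ and $\|\hat\bmu-\bmu\|_1\le1$. Let $|\phi|\le1$ and $1\le\ell\le s$. With probability at least $1-\delta$, $\List(\phi,\ell,\epsilon)$ returns $O(p^{\theta\ell})$ tuples, among them every $i\in[p]^\ell$ with $|\e[\phi\,\bar x_{i_1}\cdots\bar x_{i_\ell}]|\ge\epsilon$. It takes time $O(p^{\bo\ell/3+O(1)}\log(2/\delta))$. The implied constant factors depend on $s$, $L$ and $\epsilon$.
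\end{lemma}

\begin{lemma}\label{lem:solve}
Suppose Assumption \ref{as:pos} holds and $d\le s$, and that observations can be drawn from a mixed cell of $W$. With probability at least $1-\delta$, $\Solve(d)$ returns an element of $S^*\setminus W$ if the restriction of $f$ to the cell has an annihilator of degree at most $d$, and returns nothing otherwise. It takes time $\pi^{-O(s)}p^{\bo d+O(1)}\log(2/\delta)$.
\end{lemma}

\subsection{A faster search for correlations}

Valiant's method for alternative (ii) ends in one square matrix product. A product of $P^2\times P^2$ matrices accounts for $P^6$ terms. We show that order $P^{6+1/39}$ terms can be handled at the same cost, because the entries are themselves products. The key is the following identity.

\begin{lemma}[Splitting]\label{lem:split}
Let $Q$ be a power of two. In time $O(Q^4)$ one can construct disjoint sets $\mathcal I_1,\mathcal I_2,\mathcal I_3$, each of size at most $12Q^{1.95}$, and an identity
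\[
u_1(\xi)u_2(\xi)u_3(\xi)\,w(\zeta)=\sum_{\nu=1}^3\sum_{\alpha\in\mathcal I_\nu}\Psi_\alpha\,\Phi_\alpha(\xi,\zeta),\qquad \xi,\zeta\in[Q],
\]
valid for all $u_1,u_2,u_3,w\in\mathbb Q^Q$, with the following form. For $\alpha\in\mathcal I_\nu$, each $\Phi_\alpha(\xi,\zeta)$ is either zero or a prescribed entry of $u_\nu$. The coefficient $\Psi_\alpha$ is a signed sum of at most $Q$ prescribed products, each consisting of one entry of $w$ and one entry of each $u_{\nu'}$ with $\nu'\ne\nu$.
\end{lemma}

Thus a vector of length $Q^2$ lies in the sum of three subspaces of dimension $O(Q^{1.95})$, each of which depends on only one of $u_1,u_2,u_3$.

\begin{proposition}\label{prop:transform}
Let $P$ be an integer and $Q$ a power of two with $12Q^{1.95}\le P$. Given rational arrays $h$ and $u_\nu,w_\nu,z_\nu$ $(\nu=1,2,3)$, all the numbers
\begin{equation}\label{eq:F}
F(i_1,i_2,i_3)=\sum_{\xi,\zeta\in[Q]}\ \sum_{\tau\in[P^2]}h(\xi,\zeta,\tau)\prod_{\nu=1}^3u_\nu(i_\nu,\xi)\,w_\nu(i_\nu,\zeta)\,z_\nu(i_\nu,\tau),
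\end{equation}
for $i_1,i_2,i_3\in[P]$, can be computed in time $O(P^{2\bo})$.
\end{proposition}

\begin{proposition}\label{prop:search}
Let $(\bx,\phi)$ have any law on $\{0,1\}^p\times\{-1,1\}$, and put $\gamma(T)=\e[\phi\,\chi_T(\bx)]$ and $C=10^4$. Let $t\le p$ and $0<\rho\le1/2$. The routine $\Search(t,\rho)$ takes time $\rho^{-O(1)}p^{\bo t/3.012+O(1)}\log(2/\delta)$, and with probability at least $1-\delta$ the following hold.
\begin{enumerate}[(i)]
\item Any set $T$ that it returns has $|T|\le t$ and $|\gamma(T)|\ge\rho^C/4$.
\item It returns a set if $|\gamma(T)|\ge\rho$ for some $T$ with $|T|\le t$.
\end{enumerate}
\end{proposition}

\begin{remark}
With $k$ signals missing, the exponents of the three steps are $2\bo k/9$, $\bo(k-d_k)/3.012$ and $\bo d_k$, up to $O(1)$. The choice of $d_k$ makes the last two equal to $\bo k/4.012=\omega k/4.01$, again up to $O(1)$, and the first is smaller.
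\end{remark}

\section{Examples}\label{sec:examples}

By conditioning on $\bx'$, Assumption \ref{as:conc} follows once $\langle\bx-\bmu,\bm v\rangle$ has $L_s$ norm at most $Lp^\theta$ for every fixed $\bm v\in[-1,1]^p$.

\begin{example}[Independent blocks]
Suppose the predictors form independent blocks of size at most $b$, with any dependence inside blocks that respects Assumption \ref{as:pos}. Hoeffding's inequality bounds the norm by $O(\sqrt{pb})$. So $\theta=1/2$ for product designs, and $\theta=0.56$ for $b\le p^{0.12}$.
\end{example}

\begin{example}[Markov chains]
Suppose the predictors, in some unknown order, form a Markov chain whose initial and transition probabilities lie in $[\pi_0,1-\pi_0]$. Assumption \ref{as:pos} holds with $\pi=\pi_0^2$. The Doob martingale of $\langle\bx,\bm v\rangle$ has increments at most $\sum_{l\ge0}(1-2\pi_0)^l$, so Azuma's inequality gives $\theta=1/2$.
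\end{example}

\begin{example}[Latent Gaussian designs]
Let $\bm z\sim N(\bm 0,\Sigma)$. Given $\bm z$, let the $x_j$ be independent with means $\psi_j(z_j)\in[\pi,1-\pi]$, where each $\psi_j$ is $1$-Lipschitz. Gaussian concentration and Hoeffding's inequality bound the norm by $O(\sqrt{p(1+\lambda_{\max}(\Sigma))})$. So $\theta=0.56$ when $\lambda_{\max}(\Sigma)\le p^{0.12}$.
\end{example}

\begin{example}[Failure of the classical dichotomy]\label{ex:majority}
Let $s=|S^*|\ge3$ be odd and $Z=\sum_{j\in S^*}(-1)^{x_j}$. Give $\bx$ probability proportional to $|Z|$, and let $(-1)^y=\chi_{S^*}(\bx)\,\mathrm{sign}(Z)$. Both assumptions hold, with $\pi=1/4$ and $\theta=1/2$. Since $\chi_{S^*}Z$ is a sum of characters of order $s-1$, the response is independent of any $s-2$ predictors.

There is no annihilator of degree below $(s-1)/2$ either. Indeed, multiplying an annihilator by the indicator of a suitable value of $\chi_{S^*}$, which has degree one over $\F$, gives an annihilator of majority. A nonzero polynomial that vanishes whenever $\bx_{S^*}$ lies in a Hamming ball of radius $(s-1)/2$ has degree at least $(s+1)/2$. So both classical steps are far slower here than under the uniform design. Theorem \ref{thm:main} still applies, through alternative (i).
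\end{example}

\section{Discussion}\label{sec:discussion}

We have shown that signals with no low-order effect can be recovered under a wide class of unknown dependent designs, with a smaller exponent than was known for independent fair coins.

The results have clear limits. The response is noiseless, which is essential for $\Solve$. The number of observations is polynomial in $p$ with an exponent proportional to $s$, so the theorems concern computation and do not cover sample sizes of order $\log p$. The constants are very large, and the one in Theorem \ref{thm:main} comes from a compactness argument. We do not propose the procedure for practical use, and we report no experiments.

The main question we leave open is whether Assumption \ref{as:conc} can be dropped. Theorem \ref{thm:tri} does not need it. It serves only to find the lists of dependent tuples and to keep them short, and it fails under a strong common factor. It would also be interesting to find the best exponent in Lemma \ref{lem:split}, since any improvement there improves Theorem \ref{thm:uniform}.

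\appendix
\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}

We use Theorem \ref{thm:tri}, Lemmas \ref{lem:list} and \ref{lem:solve}, and Proposition \ref{prop:search}, whose proofs below are independent of this one. Implied constant factors may depend on $s$, $\pi$ and $L$, and we may assume that $p$ is large. Assumption \ref{as:pos} and the chain rule give
\begin{equation}\label{eq:pos}
\p(\bx_T=a\mid E)\ge\pi^{|T|}
\end{equation}
for every nonempty event $E$ determined by the variables outside $T$.

\medskip\noindent\emph{The constants.} Let $5\le k\le s$ and $d=d_k$, and let $f$ be a nonconstant function on $\{0,1\}^k$ with no annihilator of degree at most $d$. Consider the largest absolute value of the quantities in Theorem \ref{thm:tri}(i) and (ii). It is a continuous function of the law of $\bx$ and of $(\mu_j)$, and by that theorem it is positive. It is therefore bounded away from zero on the compact set where all point masses are at least $\pi^k$ and all $\mu_j\in[\pi,1-\pi]$. There are finitely many pairs $(k,f)$, so a single rational $\epsilon=\epsilon(s,\pi)\in(0,1/2]$ is a lower bound for all of them. Put $\eta=\pi^s\epsilon^C/4$, with $C$ as in Proposition \ref{prop:search}.

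Let $\hat\bmu$ be the mean of $p^3$ observations, clipped to $[\pi,1-\pi]^p$. By Hoeffding's inequality, $\|\hat\bmu-\bmu\|_1\le1$ with probability $1-O(1/p)$. We condition on this event.

\medskip\noindent\emph{Implementation.} Each recursive call either lowers $k$ or raises $q$, and $q\le2/\eta$. So the depth of the recursion and $|W|$ are bounded by constants. By \eqref{eq:pos}, every cell has probability at least $\pi^{|W|}$, and in a mixed cell each value of $y$ has conditional probability at least $\pi^s$. Hence $O(\log p)$ observations show every cell with all of its response values, except with probability $p^{-s-5}$. This implements line 1. No cell is mixed exactly when $S^*\subseteq W$, and in that case the output is $S^*$.

By rejection we can sample from a cell, or from one class within a mixed cell, at constant expected overhead. To run $\Search$, we draw $b\in\{0,1\}$ uniformly, draw $\bx$ from the class $y=b$ of the cell, and set $\phi=2b-1$. Then
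\[
\gamma(T)=\frac{\cov(y,\chi_T)}{2\,\textup{Var}(y)},
\]
with moments taken in the cell. Since $\pi^s/2\le\textup{Var}(y)\le1/4$,
\begin{equation}\label{eq:cov}
\pi^s|\gamma(T)|\le|\cov(y,\chi_T)|\le|\gamma(T)|.
\end{equation}
Every subroutine is run with $\delta=p^{-s-5}$.

\medskip\noindent\emph{Running time.} As long as no subroutine fails, a call with parameter $k$ makes $O(p^{\theta\ell})$ calls with parameter $k-\ell$, for each $\ell\ge0$. The depth is bounded, so there are $O(p^{\theta(s-k)})$ calls with parameter $k$ in all. A call with $k\le4$ takes time $O(p^{O(1)})$. A call with $k\ge5$ takes time $O(p^{\omega k/4.01+O(1)})$, apart from its recursive calls, because each of $\bo\ell_k/3$, $\bo(k-d_k)/3.012$ and $\bo d_k$ is at most $\bo k/4.012+O(1)$. The total is $O(p^{cs+O(1)})$. The overhead of rejection sampling exceeds its mean by a factor $p$ with probability at most $1/p$, and this factor is absorbed in the exponent. There are $O(p^{s+4})$ tests and subroutine calls up to the first failure, so the probability of any failure is $O(1/p)$.

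\medskip\noindent\emph{Correctness.} Assume that nothing fails. It remains to show that the procedure produces an output. Fix $S\supseteq S^*$ with $|S|=s$. Call $(W,k,q)$ \emph{good} if $|S\setminus W|=k$, and either $S^*\subseteq W$ or some mixed cell satisfies
\[
\p(y=1\mid\bx_W=a)\ge q\eta/2 .
\]
Any triple with $|S\setminus W|=k$ and $q=0$ is good, and in particular the initial call is good. A good call with $S^*\subseteq W$ or $k\le4$ produces the output. We show that every other good call has a good child. Since the depth is bounded, this completes the proof.

Take a mixed cell as in the definition. Apply Theorem \ref{thm:tri} to the restriction of $f$ to the cell, the conditional law of $\bx_{S\setminus W}$, the centers $\hat\mu_j$, and $d=d_k$. By \eqref{eq:pos} and the choice of $\epsilon$, there are three cases.

In the first case, a quantity in (i) has absolute value at least $\epsilon$ for some $T\subseteq S\setminus W$. The corresponding unconditional expectation has absolute value at least $\pi^{|W|}\epsilon$. So $\List$ finds $T$, and the child $(W\cup T,k-|T|,0)$ is good.

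In the second case, a covariance in (ii) has absolute value at least $\epsilon$. By \eqref{eq:cov} and Proposition \ref{prop:search}, $\Search$ returns a set $T$, disjoint from $W$, with $|\cov(y,\chi_T)|\ge\eta$. If $j=|T\cap S|\ge1$, the child $(W\cup T,k-j,0)$ is good. Suppose instead that $T\cap S=\emptyset$. Within the cell, let $\Delta=\e[y\mid\bx_T]-\e y$. Then
\[
\eta\le|\e[\Delta\chi_T]|\le\e|\Delta|=2\,\e\max(\Delta,0).
\]
So fixing $\bx_T$ to a suitable value raises the conditional probability of $y=1$ by at least $\eta/2$. The resulting cell is still mixed, since no further signal has been fixed. It follows that $(q+1)\eta/2\le1$. Hence the child $(W\cup T,k,q+1)$ is called, and it is good.

In the third case, there is an annihilator of degree at most $d_k$. Then $\Solve$ returns some $j\in S^*\setminus W$, and the child $(W\cup\{j\},k-1,0)$ is good. \qed

\subsection{Proof of Theorem \ref{thm:uniform}}

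We maintain a set $W\subseteq S^*$, initially empty, and put $k=s-|W|$. A sample of size $2^{O(s)}\log(2p/\delta)$ shows every cell of $W$ with all of its response values. If no cell is mixed, then $W=S^*$ and the truth table is known. If $k\le4$, we test all extensions of $W$ by at most $k$ variables.

Otherwise we pick a mixed cell, from which we can sample at overhead $2^{O(s)}$. Regard the restriction of $f$ as a function of $k$ variables outside $W$. Apply Theorem \ref{thm:tri} with the uniform law, $\mu_j=1/2$ and $d=d_k$. The quantity in (i) is now a nonzero multiple of $\cov(f,\chi_T)$, and $\ell_k\le k-d_k$. So (i) implies (ii), and therefore (ii) or (iii) holds.

Run $\Search(k-d_k,2^{-s})$ and $\Solve(d_k)$ in the cell. Every covariance $\cov(f,\chi_T)$ is an integer multiple of $2^{-s}$, and it can be nonzero only if $\emptyset\ne T\subseteq S^*$. So anything that either routine returns consists of new signals, and by \eqref{eq:cov} at least one of them returns something. We add it to $W$ and repeat. There are at most $s$ rounds. Allowing each step a failure probability $\delta/(10s)$ gives the stated time. \qed

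\subsection{Proof of Theorem \ref{thm:tri}}

Suppose that (i) and (ii) fail. Let $D_b$ be the mass function of $\bx$ given $f(\bx)=b$, and let $\bar D=(D_0+D_1)/2$. Let $M(\bx)=\prod_jM_j(x_j)$, where $M_j(1)=\mu_j$ and $M_j(0)=1-\mu_j$. Write $\chi=\chi_{[k]}$.

If a function on the cube is orthogonal, under counting measure, to all polynomials of degree at most $t$, then it is a combination of the $\chi_T$ with $|T|>t$. So it equals $\chi$ times a real polynomial of degree at most $k-t-1$. The failure of (i) says that $D_0$, $D_1$ and $M$ have the same moments up to order $k-m-1$. The failure of (ii) says that $D_0$ and $D_1$ have the same moments up to order $k-d$. Since $D_0$ and $D_1$ are supported on $f^{-1}(0)$ and $f^{-1}(1)$, we obtain
\begin{equation}\label{eq:GR}
\bar D=M+\chi R,\qquad (1-2f)\bar D=\tfrac12(D_0-D_1)=\chi G,
\end{equation}
where $\deg R\le m$ and $\deg G\le d-1\le m$.

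\medskip\noindent\emph{Step 1: $R=0$.} Squaring both equations in \eqref{eq:GR} gives
\begin{equation}\label{eq:square}
2M\chi R=(G^2-R^2)-M^2 .
\end{equation}
Suppose $R\ne0$, and let $\prod_{j\in J}x_j$ be a monomial of $R$ of largest degree. Since $k\ge3m+2$, we can choose a set $I$ of $2m+1$ coordinates and one further coordinate $j_0$, all outside $J$. For a function $u$ on $\{0,1\}$, define
\[
\Lambda_ju=u(1)-u(0)\quad(j\in I),\qquad \Lambda_{j_0}u=\mu_{j_0}^2u(0)-(1-\mu_{j_0})^2u(1).
\]
Apply all these functionals to \eqref{eq:square}, each in its own coordinate. The $2m+1$ differences remove $G^2-R^2$, which has degree at most $2m$. The functional $\Lambda_{j_0}$ removes $M^2$. So the right side becomes zero.

On the left, $M\chi=\prod_jv_j(x_j)$ with $v_j(0)=1-\mu_j$ and $v_j(1)=-\mu_j$. We have $\Lambda_jv_j=-1$ for $j\in I$, and $\Lambda_{j_0}v_{j_0}=\mu_{j_0}(1-\mu_{j_0})$. These numbers are nonzero. Hence the left side becomes a nonzero constant times
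\[
\tilde R\prod_{j\notin I\cup\{j_0\}}v_j(x_j),
\]
where $\tilde R$ is obtained from $R$ by substituting the number $\Lambda_j(x_jv_j)/\Lambda_jv_j$ for $x_j$, for each $j\in I\cup\{j_0\}$. No monomial of $R$ properly contains $J$, so the substitution leaves the coefficient of $\prod_{j\in J}x_j$ unchanged. Thus $\tilde R\ne0$. The $v_j$ never vanish, and we have a contradiction.

\medskip\noindent\emph{Step 2: reduction modulo two.} By Step 1, $G=(1-2f)\prod_jv_j(x_j)$. By Chevalley's extension theorem \citep[Theorem 10.2]{matsumura1986}, there is a local subring $\mathcal O\subset\mathbb R$ whose maximal ideal $\mathfrak m$ contains $2$, such that $r\in\mathcal O$ or $1/r\in\mathcal O$ for every nonzero real $r$.

Replacing $x_j$ by $1-x_j$ preserves degrees. So we may assume that $v_j(1)/v_j(0)=1+e_j$ with $e_j\in\mathcal O$, for all $j$. Put $V=\prod_j(1+e_jx_j)$. Then $V-2Vf$ is a constant multiple of $G$, and has degree at most $d-1$.

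Let $c_T$ be the coefficient of $\prod_{j\in T}x_j$ in the multilinear polynomial that represents $Vf$. The function $Vf$ takes values in $\mathcal O$, so $c_T\in\mathcal O$ by M\"obius inversion. The degree bound gives
\[
2c_T=\prod_{j\in T}e_j\qquad\text{whenever }|T|\ge d .
\]
Now let $|T|\ge d+1$. The product on the right lies in the prime ideal $\mathfrak m$, so $e_j\in\mathfrak m$ for some $j\in T$. The same identity for $T\setminus\{j\}$ then gives $c_T=e_j\,c_{T\setminus\{j\}}\in\mathfrak m$.

It follows that $V$ and $Vf$, and hence $V(1-f)$, have degree at most $d$ modulo $\mathfrak m$. The function $Vf$ vanishes on $f^{-1}(0)$, the function $V(1-f)$ vanishes on $f^{-1}(1)$, and one of the two equals $1$ at the origin. The field $\mathcal O/\mathfrak m$ has characteristic two, so there is an $\F$-linear map from it to $\F$ that sends $1$ to $1$. Applying this map to the coefficients of the reduced polynomial that equals $1$ at the origin gives an annihilator of degree at most $d$. \qed

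\subsection{Proof of Lemma \ref{lem:list}}

Replacing $\bmu$ by $\hat\bmu$ changes the inner product in Assumption \ref{as:conc} by at most $2$. Put $L'=L+2$. For any function $\psi$ of an observation with $|\psi|\le1$, and any $1\le r\le s$,
\begin{equation}\label{eq:energy}
\sum_{i\in[p]^r}\big(\e[\psi\,\bar x_{i_1}\cdots\bar x_{i_r}]\big)^2=\e\big[\psi\psi'\langle\bar\bx,\bar\bx'\rangle^r\big]\le(L'p^\theta)^r,
\end{equation}
where primes denote an independent copy.

Let $\gamma(i)=\e[\phi\,\bar x_{i_1}\cdots\bar x_{i_\ell}]$. For a constant $K\ge L'$ to be chosen, put $g=\lceil Kp^{2/3}\rceil$ and $N=g^{\lceil\ell/2\rceil}$. Let $\hat\gamma(i)$ be the empirical version of $\gamma(i)$ on $N$ observations. For $j\in[\ell]$, choose independent uniformly random maps $h_j:[p]\to[g]$ and $\sigma_j:[p]\to\{-1,1\}$. Write $h(i)=(h_j(i_j))_{j\le\ell}$ and $\sigma(i)=\prod_j\sigma_j(i_j)$. For $u\in[g]^\ell$, $j\in[\ell]$ and $v\in[p]$, compute
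\[
Z_{j,v}(u)=\sum_{i:\ h(i)=u,\ i_j=v}\sigma(i)\,\hat\gamma(i).
\]
For fixed $(j,v)$, each observation contributes to $Z_{j,v}$ a tensor product of $\ell$ vectors of length $g$. Splitting the $\ell$ positions into two halves expresses $Z_{j,v}$ as one matrix product with all dimensions at most $N=O(p^{(\ell+1)/3})$. For each $u$, form the candidate tuple whose $j$th entry maximizes $|Z_{j,v}(u)|$ over $v$.

Fix $i^*$ with $|\gamma(i^*)|\ge\epsilon$. Let $E_{j,v}$ be the sum defining $Z_{j,v}(h(i^*))$ with the term $i=i^*$ omitted. A tuple that differs from $i^*$ exactly in the positions of $I$ has the same hash value with probability $g^{-|I|}$. The signs $\sigma(i)$ are orthonormal, and $\e\hat\gamma(i)^2\le\gamma(i)^2+1/N$. Applying \eqref{eq:energy} with $\psi=\phi\prod_{l\notin I}\bar x_{i^*_l}$, we get for each $j$
\[
\sum_v\e E_{j,v}^2\le\sum_{\emptyset\ne I\subseteq[\ell]}g^{-|I|}\Big((L'p^\theta)^{|I|}+\frac{p^{|I|}}N\Big)\le\frac{2^\ell(L'+1)}K .
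\]
Here we used $\theta\le2/3$ and $N\ge p^{\ell/3}$. Also $\textup{Var}(\hat\gamma(i^*))\le1/K$. For $K$ large enough, Markov's inequality shows that with probability at least $1/2$ we have $|\hat\gamma(i^*)|\ge\epsilon/2$ and $|E_{j,v}|<\epsilon/4$ for all $j$ and $v$. In that case the candidate for $u=h(i^*)$ is $i^*$.

Repeat this $O(\log(2p/\delta))$ times, so that all such $i^*$ are candidates with probability at least $1-\delta/2$. Then estimate $\gamma$ at all candidates to within $\epsilon/4$, using $O(\log(2p/\delta))$ fresh observations. Keep the distinct candidates whose estimate is at least $3\epsilon/4$ in absolute value. They satisfy $|\gamma(i)|\ge\epsilon/2$, so by \eqref{eq:energy} there are at most $4(L'p^\theta)^\ell/\epsilon^2$ of them.

For the time bound, run this construction with $\delta=1/10$. It has $O(N^2\log p)$ candidates and takes time $O(p^{\bo\ell/3+O(1)})$. For smaller $\delta$, run it $O(\log(2/\delta))$ times and keep the tuples returned by more than half of the runs. This is correct whenever more than half of the runs succeed. \qed

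\subsection{Proof of Lemma \ref{lem:solve}}

Let $f_a$ be the restriction of $f$ to the cell. We consider polynomials over $\F$ in the variables outside $W$. A nonzero polynomial of degree at most $r$ is nonzero with probability at least $\pi^r$ in the cell. To see this, fix all variables outside a monomial of largest degree. The remaining polynomial is still nonzero, and \eqref{eq:pos} applies.

Let $N\le(p+1)^d$ be the number of monomials of degree at most $d$. Draw $\lceil\pi^{-2s}(N+\log(2/\delta))\rceil$ observations from the cell. If $g$ has degree at most $d$ and does not vanish on $f_a^{-1}(b)$, then $g\cdot\one(f_a=b)$ is a nonzero polynomial of degree at most $2s$. Take a union bound over the $2^{N+1}$ pairs $(g,b)$. With probability at least $1-\delta$, every $g$ of degree at most $d$ that vanishes on the observations of class $b$ vanishes on all of $f_a^{-1}(b)$. So kernel computations in degrees $1,\dots,d$ find an annihilator $g$ of least degree, if one of degree at most $d$ exists. Processing the observations in blocks of $N$ gives the stated time.

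Since the cell is mixed, $g$ is not constant. Let $x_j$ be a variable of $g$, and write $g=g_0+x_jg_1$ with $g_0,g_1$ free of $x_j$ and $g_1\ne0$. If $f_a$ did not depend on $x_j$, then $g_1$ would be an annihilator of smaller degree. Hence $j\in S^*\setminus W$. \qed

\subsection{Proof of Lemma \ref{lem:split}}

We regard the subsets of a finite set $A$ as a vector space over $\F$, with $+$ denoting symmetric difference. For $0<z<1$, let $\kappa(z)=\sqrt{(1+z)/2}$. We first claim that there is a subspace $\mathcal C$ with
\begin{equation}\label{eq:code}
|\mathcal C|\ge\tfrac12\kappa(z)^{-|A|},\qquad\sum_{\emptyset\ne B\in\mathcal C}z^{|B|}\le2\kappa(z)^{|A|}.
\end{equation}
Give $B$ the weight $z^{|B|}$, so that the total weight is $(1+z)^{|A|}$. A subspace of dimension $j<|A|$ has at least $2^{|A|-j-1}$ nontrivial cosets. One of them therefore has weight at most $2^{j+1}\kappa(z)^{2|A|}$. Starting from the zero space, adjoin the lightest such coset repeatedly, and stop at the largest dimension $r$ with $2^r\le\kappa(z)^{-|A|}$. The weight added is at most $2^{r+1}\kappa(z)^{2|A|}$, which proves \eqref{eq:code}.

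Let $Q=2^\lambda$ and identify $[Q]$ with $\{0,1\}^\lambda$. Put
\[
\kappa_2=\kappa(1/2)=\sqrt3/2,\qquad\kappa_1=\kappa(\kappa_2).
\]
Then $\kappa_1^{20}=((2+\sqrt3)/4)^{10}=0.4998\ldots<1/2$, so $\kappa_1^\lambda\le Q^{-0.05}$. Let $\mathcal C$ be given by \eqref{eq:code} for the set $[\lambda]$ and $z=\kappa_2$. For each nonempty $A\in\mathcal C$, let $\mathcal C_A$ be given by \eqref{eq:code} for the set $A$ and $z=1/2$.

For $A\subseteq[\lambda]$, let $(\xi^A,\zeta^A)$ be the pair obtained from $(\xi,\zeta)$ by exchanging $\xi_j$ and $\zeta_j$ for all $j\in A$. This defines a group action, and $A$ fixes $Q^22^{-|A|}$ pairs. We have
\begin{align*}
u_1(\xi)u_2(\xi)u_3(\xi)w(\zeta)
={}&u_1(\xi)\Big[\sum_{A\in\mathcal C}u_2(\xi^A)u_3(\xi^A)w(\zeta^A)\Big]\\
&-\sum_{\emptyset\ne A\in\mathcal C}u_2(\xi^A)\Big[\sum_{B\in\mathcal C_A}u_1(\xi^B)u_3(\xi^{A+B})w(\zeta^{A+B})\Big]\\
&+\sum_{\emptyset\ne A\in\mathcal C}\ \sum_{\emptyset\ne B\in\mathcal C_A}u_3(\xi^{A+B})\Big[u_1(\xi^B)u_2(\xi^A)w(\zeta^{A+B})\Big].
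\end{align*}
Indeed, the terms with $B=\emptyset$ in the second line cancel the terms with $A\ne\emptyset$ in the first, and the other terms of the second line cancel the third.

Each bracket is constant on the classes of a fixed partition of the pairs $(\xi,\zeta)$, described below. For every bracket in line $\nu$ and every class, create an index $\alpha\in\mathcal I_\nu$. Let $\Psi_\alpha$ be the value of the bracket on the class, with the sign of the line. Let $\Phi_\alpha$ be the indicator of the class times the factor in front of the bracket. These have the required form, and it remains to count the classes.

In the first line the classes are the orbits of $\mathcal C$. By Burnside's lemma, \eqref{eq:code} and $1/2\le\kappa_2$,
\[
|\mathcal I_1|=\frac{Q^2}{|\mathcal C|}\sum_{A\in\mathcal C}2^{-|A|}\le2\kappa_1^\lambda Q^2(1+2\kappa_1^\lambda)\le6\kappa_1^\lambda Q^2 .
\]
In the second line the classes are the orbits of $\mathcal C_A$, and in the same way
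\[
|\mathcal I_2|\le\sum_{\emptyset\ne A\in\mathcal C}6\kappa_2^{|A|}Q^2\le12\kappa_1^\lambda Q^2 .
\]
In the third line, let $j\in B\subseteq A$. The $j$th coordinates of $\xi^B$, $\xi^A$ and $\zeta^{A+B}$ all equal $\zeta_j$. So the bracket does not depend on $(\xi_j)_{j\in B}$, and we take the classes obtained by fixing all the other bits. Then
\[
|\mathcal I_3|=\sum_{\emptyset\ne A\in\mathcal C}\ \sum_{\emptyset\ne B\in\mathcal C_A}2^{-|B|}Q^2\le\sum_{\emptyset\ne A\in\mathcal C}2\kappa_2^{|A|}Q^2\le4\kappa_1^\lambda Q^2 .
\]
All three counts are at most $12Q^{1.95}$. The subspaces and classes can be listed directly in time $O(Q^4)$. \qed

\subsection{Proof of Proposition \ref{prop:transform}}

For $i=(i_1,i_2,i_3)$, apply Lemma \ref{lem:split} to the vectors $u_\nu(i_\nu,\cdot)$ and $w=\prod_\nu w_\nu(i_\nu,\cdot)$. For $\alpha\in\mathcal I_\nu$, the function $\Phi_\alpha$ depends on $i$ only through $i_\nu$. Hence
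\[
F(i)=\sum_{\nu=1}^3\sum_{\alpha\in\mathcal I_\nu}\Psi_\alpha(i)\,G_\nu(\alpha,i),
\]
where
\begin{align*}
H_\nu(\alpha,i_\nu,\tau)&=\sum_{\xi,\zeta}\Phi_\alpha(i_\nu;\xi,\zeta)\,h(\xi,\zeta,\tau),\\
G_\nu(\alpha,i)&=\sum_\tau\big[H_\nu(\alpha,i_\nu,\tau)\,z_\nu(i_\nu,\tau)\big]\prod_{\nu'\ne\nu}z_{\nu'}(i_{\nu'},\tau).
\end{align*}
There are at most $P^2$ values of each of $(\alpha,i_\nu)$, $(\xi,\zeta)$, $\tau$ and $(i_{\nu'})_{\nu'\ne\nu}$. So $H_\nu$ and $G_\nu$ are each given by one matrix product with all dimensions at most $P^2$, at cost $O(P^{2\bo})$.

For fixed $\alpha$, the coefficient $\Psi_\alpha(i)$ is a sum of at most $Q\le P$ terms of the form $a(i_1)b(i_2)c(i_3)$. All its values come from the product of a $P^2\times P$ matrix and a $P\times P$ matrix, at cost $O(P^{1+\bo})$. Over all $\alpha$ this is $O(P^{2+\bo})$. The final sums cost $O(P^4)$. Since $\bo\ge2$, both are $O(P^{2\bo})$. \qed

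\subsection{Proof of Proposition \ref{prop:search}}

Put $a=\lceil(t+3)/6.024\rceil$ and $a'=\lfloor1.008a\rfloor$, so that $3a+3a'\ge t$. Write $t=t_1+\dots+t_6$ with $t_1,t_2,t_3\le a$ and $t_4,t_5,t_6\le a'$. Let $\mathcal L_\nu$ list the subsets of $[p]$ of size at most $t_\nu$, and put $P=(p+1)^a$. The first three lists have length at most $P$, and we pad them to length $P$ with copies of the empty set. The last three have length at most $P^{1.008}$. Note that $P^{2\bo}\le p^{\bo t/3.012+O(1)}$.

For a choice $i=(i_1,\dots,i_6)$ of one member of each list, let $T(i)$ be their symmetric difference, and put $\gamma(i)=\gamma(T(i))$. The sets $T(i)$ are exactly the sets of size at most $t$. Call $i$ \emph{light} if $|\gamma(i)|<\rho^C$.

We describe one trial. It produces a collection of candidates and estimates all their correlations to within $\rho^C/4$ on fresh observations. It proposes a candidate whose estimate is at least $3\rho^C/4$ in absolute value, if there is one. When the estimates are accurate, a proposal has $|\gamma|\ge\rho^C/2$, and a proposal is made whenever some candidate is not light.

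If $P\le\rho^{-C}$, or if $P$ is below a suitable absolute constant, all of the at most $P^{6.024}$ tuples are candidates. Otherwise, let $r=\lceil\log P/(C\log(1/\rho))\rceil$. Then
\[
\rho^{Cr}\le1/P,\qquad\rho^r\ge\rho P^{-1/C}\ge P^{-2/C}.
\]
A \emph{compound observation} is formed from $r$ fresh observations by adding their predictors modulo two and multiplying their values of $\phi$. For it, $\phi\chi_T$ has mean $\gamma(T)^r$.

Let $Q$ be the largest power of two with $12Q^{1.95}\le P$, so that $Q\ge P^{20/39}/8$. Draw three batches of compound observations, of sizes $n_1=n_2=Q$ and $n_3=P^2$, indexed by $\xi$, $\zeta$ and $\tau$. Let $\hat\gamma_b(i)$ be the average of $\phi\chi_{T(i)}$ in batch $b$, and put $\Gamma(i)=\hat\gamma_1(i)\hat\gamma_2(i)\hat\gamma_3(i)$. Give each member of $\mathcal L_4$, $\mathcal L_5$ and $\mathcal L_6$ an independent random sign, and define
\[
F(i_1,i_2,i_3)=\sum_{i_4,i_5,i_6}\sigma_4(i_4)\sigma_5(i_5)\sigma_6(i_6)\,\Gamma(i).
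\]
This has the form \eqref{eq:F}. The arrays $u_\nu,w_\nu,z_\nu$ hold the values of $\chi_{i_\nu}$ on the three batches, and
\[
h(\xi,\zeta,\tau)=\frac{\phi_\xi\phi_\zeta\phi_\tau}{Q^2P^2}\prod_{\nu=4}^6\ \sum_{A\in\mathcal L_\nu}\sigma_\nu(A)\chi_A(\bx_\xi)\chi_A(\bx_\zeta)\chi_A(\bx_\tau).
\]
Each of the three sums in $h$ is a matrix product with dimensions at most $Q^2$, $P^{1.008}$ and $P^2$. So by Proposition \ref{prop:transform}, all values of $F$ cost $O(P^{2\bo})$. Choose a triple that maximizes $|F|$. Its completions, of which there are at most $P^{3.024}$, are the candidates.

Suppose $|\gamma(i^*)|\ge\rho$. We show that with probability at least $1/10$ some candidate is not light. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ as $P\to\infty$ we have $|\hat\gamma_b(i)-\gamma(i)^r|\le n_b^{-1/2}\log P$ for all $i$ and $b$. On this event,
\[
|\Gamma(i^*)|\ge\tfrac18P^{-6/C}=\tfrac18P^{-0.0006},\qquad|\Gamma(i)|\le\frac{8\log^3P}{QP}\quad\text{for every light }i .
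\]
Condition on such batches. Apply Hoeffding's inequality to the sums over $i_4$, $i_5$ and $i_6$ in turn, with a union bound each time. With probability $1-o(1)$, every triple all of whose completions are light satisfies
\[
|F|\le(P^{0.504}\log P)^3\,\frac{8\log^3P}{QP}\le64\,P^{-0.0008}\log^6P<\tfrac18P^{-0.0006}.
\]
On the other hand, a sum with independent random signs is at least as large in absolute value as any given one of its terms, with probability at least $1/2$. Using this three times, $|F(i_1^*,i_2^*,i_3^*)|\ge|\Gamma(i^*)|$ with probability at least $1/8$. So with probability at least $1/10$ the maximizing triple has a completion that is not light.

With $\rho^{-O(1)}\log P$ observations for the estimates, a trial therefore proposes a set with $|\gamma|\ge\rho^C/2$ with probability at least $1/20$. It takes time $\rho^{-O(1)}p^{\bo t/3.012+O(1)}$. Run $O(\log(2/\delta))$ trials.

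It remains to select among the proposals. Estimate the correlation of each distinct proposal to within $\rho^C/8$, using $\rho^{-O(1)}\log(2P/\delta)$ fresh observations. Return one whose estimate is at least $3\rho^C/8$ in absolute value, if there is one. Then (i) and (ii) hold with probability at least $1-\delta$. If $\log(2/\delta)\le P^4$, there are $O(P^4)$ proposals, and this last step is within the time bound. If $\log(2/\delta)>P^4$, we replace the whole procedure by a direct one. Compute the empirical correlations of all the sets $T(i)$ on $\rho^{-O(1)}\log(2P/\delta)$ observations, and return a set by the same rule. Splitting the lists as $\{1,2,4\}$ and $\{3,5,6\}$, each block of $P^3$ observations requires one matrix product with dimensions at most $P^{3.016}$. The cost per observation is $p^{O(1)}P^{3.016\bo-3}\le p^{O(1)}P^{2\bo}$, which is again within the bound. \qed

\end{document}
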